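\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Conformal invariance of excitations in planar optimal matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

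\begin{abstract}
When points are inserted into an optimal matching, the old and the new matchings differ along a path. Numerical work on random bipartite matching in the plane has led to the prediction that such paths are conformally invariant and described by $\SLE_2$. We prove this for the Euclidean assignment problem with quadratic cost. If points may be matched to the boundary, the path converges to radial $\SLE_2$. For perfect matchings of a convex domain, it converges to a branch of the continuum free uniform spanning tree. One step of the proof uses the order structure of the dual problem that underlies the $L^1$-contraction principle of Jacobs, Kim and Tong. We show that, given the largest dual maximizer, the path is exactly a loop-erased random walk on the associated power diagram.
\end{abstract}

\maketitle

\section{Introduction}

The Euclidean assignment problem asks for the cheapest way to pair two clouds of points. For red points $X_1,\dots,X_n$ and blue points $y_1,\dots,y_n$ in a bounded domain $D\subset\RR^2$, it reads
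\begin{equation*}
\text{minimize }\ \sum_{i=1}^n\tfrac12|X_i-y_{\sigma(i)}|^2\ \text{ over all permutations }\sigma.\tag{P}
\end{equation*}
We choose the red points at random and study how the minimizer responds to a local change of the data. Insert a red point at $a$ and a blue point at $b$, and solve (P) again. The edges that belong to exactly one of the two optimal matchings form a path from $a$ to $b$. This is the shortest augmenting path of combinatorial optimization. As in the physics literature, we call it an \emph{excitation}.

\medskip

The optimal cost is by now well understood. Its order was found by Ajtai, Koml\'os and Tusn\'ady \cite{AKT}. The leading constant was predicted in \cite{CLPS} and established in \cite{AST}, and recent work treats other powers of the distance \cite{AGGT}. For transport to the uniform measure, limit laws are known for the cost \cite{FM26} and for local averages of the displacement \cite{GH}. These results compare the matching with a PDE at scales much larger than the distance between points. They do not describe an excitation, which is invisible in such averages.

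\medskip

Excitations have been studied numerically, mainly for minimum-weight matchings of lattices with random edge weights. Middleton \cite{Mid} measured a fractal dimension very close to $5/4$. Caracciolo, Fabbricatore, Gherardi, Marino, Parisi and Sicuro \cite{CFG} gave evidence that excitations of planar matchings are conformally invariant, with a limit that depends only on whether the problem is bipartite. In the bipartite case they found agreement with the loop-erased random walk, whose scaling limit is $\SLE_2$ \cite{Sch,LSW}. We know of no random optimal matching problem for which this prediction has been proved. The difficulty is that the known proofs of convergence to SLE rely on a Markov property of the discrete curve, and the solution of an optimization problem with frozen disorder has no evident one.

\medskip

We prove the prediction for the Euclidean assignment problem. One step of the proof uses the observation behind the $L^1$-contraction principle of Jacobs, Kim and Tong \cite[Lemma 4.1]{JKT}: when one dual potential is replaced by another, mass can leave the set where the potential has increased, but cannot enter it. In \cite{JKT} this order structure gives a comparison principle for the JKO scheme and is used to study extremal dual maximizers. We use it to recognize the largest maximizer by a spanning tree, and then compute the law of that tree.

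To explain this, we write the problem in a form that allows two boundary conditions. Fix a closed set $Z$ containing no blue point, and prices $\beta_j\in(0,\infty]$. Put
\[
c_0(x)=\tfrac12\dist(x,Z)^2,\qquad c_j(x)=\tfrac12|x-y_j|^2\quad(1\le j\le n).
\]
A \emph{matching} $\sigma$ assigns an index in $\{0,\dots,n\}$ to each red point and uses every $j\geq1$ at most once. Let $A=A(\sigma)$ be the set of indices $j\ge1$ that are used. The remaining indices, including $0$, are the \emph{roots}. The \emph{primal problem} is to minimize
\begin{equation}\label{primal}
C(\sigma)=\sum_ic_{\sigma(i)}(X_i)+\sum_{j\ge1,\ j\notin A}\beta_j .
\end{equation}
The \emph{dual problem} is to maximize
\begin{equation}\label{dual}
J(p)=\sum_ip^c(X_i)-\sum_jp_j,\qquad p^c(x):=\min_{0\le j\le n}\big(p_j+c_j(x)\big),
\end{equation}
over $p\in\RR^{n+1}$ with $p_0=0$ and $p_j\ge-\beta_j$. A potential $p$ defines a \emph{power diagram}, with cells and conductances
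\begin{equation}\label{cond}
V_j(p)=\{x\in\overline D:p^c(x)=p_j+c_j(x)\},\qquad
w_{jk}(p)=\int_{V_j\cap V_k\cap D}\frac{d\cH^1}{|\nabla c_j-\nabla c_k|}.
\end{equation}
The number $w_{jk}$ is the rate at which area passes from $V_j$ to $V_k$ when $p_j$ is raised (see \cite{KMT}). Thus the Markov chain with these conductances is the infinitesimal form of the contraction principle. We shall see that the same numbers are the Jacobian factors in the law of the largest maximizer. Conditioning on that maximizer therefore supplies the missing Markov property.

\medskip

Several other ingredients have earlier sources. The deterministic relation between assignment costs, dual variables and a spanning tree is the tropical Cramer rule \cite{RST,AGG}. Random polytopes of the same kind as our set of dual maximizers go back to Dempster \cite{Dem}. A change of variables to a shortest-path potential was used by Mordant \cite{Mor} for matrices with independent entries. Our estimates for the walk use length-area arguments close to those for orthodiagonal maps \cite{GJN}; see also \cite{BG}. The passage from the walk to $\SLE_2$ follows Schramm \cite{Sch} and Lawler, Schramm and Werner \cite{LSW}, whose method was extended to general planar graphs by Yadin and Yehudayoff \cite{YY}. We give that passage in full, because our graphs change with $n$ and satisfy no local regularity assumption.

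\subsection{Assumptions and main results}
We always assume the following.
\begin{enumerate}[label=(a\arabic*)]
\item The red points $X_1,X_2,\dots$ are independent and uniform in $D$.
\item\label{a2} The blue points $y_1,\dots,y_n\in D$ are distinct and deterministic, and may depend on $n$. Their empirical measures converge weakly to the uniform distribution on $D$.
\end{enumerate}
By conditioning, our results cover two independent uniform samples. They also cover the matching of one sample to a grid. The two boundary conditions are as follows.
\begin{itemize}
\item[(W)] $D$ is a Jordan domain, $Z=\RR^2\setminus D$ and $\beta_j=c_0(y_j)$. Points of either color may then be matched to $\partial D$.
\item[(F)] $D$ is convex, $Z=\{b\}$ with $b\in D$, and $\beta_j=\infty$. We write $y_0=b$. With $n$ red points \eqref{primal} is the problem (P). With one more red point it is (P) with $b$ added to the blue points.
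\end{itemize}
In both cases the \emph{excitation from $a\in D\setminus Z$} is the polygonal path along which the optimal matching changes when a red point is inserted at $a$. Our first result is exact for each $n$.

\begin{theorem}[Law of the excitation, Proposition \ref{prop:tree} and Theorem \ref{thm:law}]\label{main1}
Almost surely, \eqref{primal} has a unique minimizer $\sigma$ and \eqref{dual} has a largest maximizer $p^+$. Condition on $(\sigma,p^+)$, and suppose that $a$ lies in no cell of a root. Then the sequence of indices visited by the excitation from $a$ is distributed as the loop erasure of the random walk with conductances $w_{jk}(p^+)$, started from the cell containing $a$ and stopped at the roots.
\end{theorem}

The condition on $a$ holds with probability tending to one, by Lemma \ref{lem:small}.

To describe the limits, let $z_1,z_2,\dots$ be distinct points of $D$. Let $\gamma^{z_1}$ be the time reversal of a radial $\SLE_2$ in $D$ aimed at $z_1$ and started from harmonic measure. Given the first $k$ curves, construct $\gamma^{z_{k+1}}$ in the same way in their complement. If it lands on an earlier curve, continue it along that curve to $\partial D$. These curves are the branches of the \emph{continuum wired spanning tree} \cite{Sch,LSW}. Their joint law is conformally invariant. Convergence of curves will always mean uniform convergence up to reparametrization.

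\begin{theorem}[Convergence to $\SLE_2$, Theorem \ref{thm:wired}]\label{main2}
Assume \textup{(W)}. As $n\to\infty$, the excitation from $a$ converges in law to $\gamma^a$, the time reversal of radial $\SLE_2$. More generally, the excitations of one configuration from distinct points $z_1,\dots,z_k$ converge jointly to $(\gamma^{z_1},\dots,\gamma^{z_k})$.
\end{theorem}

In particular the limit has Hausdorff dimension $5/4$, by \cite{Bef}.

For perfect matchings the limit is described by duality. Say that a curve $\eta$ from $a$ to $b$ in $\overline D$ \emph{respects} $\gamma^z$ if either $z\in\eta$, or $\eta$ is homotopic in $\overline D\setminus\{z\}$, with fixed endpoints, to a path in $D\setminus\gamma^z$.

\begin{theorem}[Perfect matchings, Section \ref{sec:free}]\label{main3}
Assume \textup{(F)}. As $n\to\infty$, the excitation of \textup{(P)} from $a$ to $b$ converges in law to a random simple curve $\eta$ with the following properties.
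\begin{enumerate}
\item Let $(z_k)$ be dense in $D\setminus\{a,b\}$. Almost surely exactly one simple curve from $a$ to $b$ in $\overline D$ respects every $\gamma^{z_k}$, and it has the law of $\eta$.
\item A conformal map between two bounded convex domains carries the law of $\eta$ to the corresponding law for the images of $a$ and $b$.
\item One can couple $\eta$ with $(\gamma^a,\gamma^b)$ so that, whenever these two $\SLE_2$ curves meet in $D$, $\eta$ is the arc from $a$ to $b$ in their union.
\end{enumerate}
\end{theorem}

\begin{remark}
The curve $\eta$ is the branch from $a$ to $b$ of the continuum free spanning tree. When $D$ is a square, our proof also applies to its subdivision into equal small squares. Hence $\eta$ is also the scaling limit of the loop-erased simple random walk from $a$ to $b$ on the grid in $D$.
\end{remark}

\begin{remark}
The proof of Theorem \ref{main1} uses only that the differences $c_j-c_k$ are Lipschitz with almost everywhere nonzero gradient. It therefore holds in $\RR^d$, with $\cH^{d-1}$ in \eqref{cond}, for every cost $|x-y|^q$ with $q>1$. The scaling limits use both $d=2$ and $q=2$. We do not treat lattices with independent edge weights, for which the prediction of \cite{CFG} remains open.
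\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:prelim} collects standard facts. Section \ref{sec:dual} studies the largest dual maximizer and proves Theorem \ref{main1}. Section \ref{sec:walk} contains deterministic estimates for walks on power diagrams. Theorem \ref{main2} is proved in Section \ref{sec:sle}, and Theorem \ref{main3} in Section \ref{sec:free}.

\section{Preliminary Results}\label{sec:prelim}

\subsection{Properties of spanning trees}
On a finite connected graph with symmetric conductances $w_e$, the \emph{walk} jumps from $i$ to $j$ with probability proportional to $w_{ij}$. The \emph{weighted spanning tree} has law proportional to the product of the conductances of its edges. To \emph{wire} a set of vertices is to contract it to one vertex, the root. The \emph{branch} from $i$ is the path in the tree from $i$ to the root.

\begin{lemma}[\cite{Wil,FM92}; see \cite{LP}]\label{lem:ust}\leavevmode
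\begin{enumerate}[label=\textup{(\roman*)}]
\item The branch from $i$ is distributed as the chronological loop erasure of the walk from $i$ stopped at the root. Given some branches, the rest of the tree is the weighted spanning tree with these branches wired to the root.
\item Let $K$ be a connected set of vertices. The weighted spanning trees with and without $K$ wired can be coupled so that every edge of the first belongs to the second.
\item In a plane graph, the edges dual to those missing from the tree form the weighted spanning tree of the dual graph with conductances $1/w_e$.
\end{enumerate}
\end{lemma}

\subsection{Properties of planar curves}

\begin{lemma}[\cite{AB}]\label{lem:AB}
A family of curves in a bounded set is relatively compact if, for every $r>0$, each curve can be divided into at most $N(r)$ consecutive pieces of diameter at most $r$.
\end{lemma}

We also use the radial Loewner equation \cite{Law,Pom}. Let $D'$ be a bounded simply connected domain with locally connected boundary. Let $\gamma$ be a simple curve from $\partial D'$ to $a\in D'$ that meets $\partial D'$ only at its start. Let $g_t$ map $D_t=D'\setminus\gamma[0,t]$ conformally onto the unit disc, with $g_t(a)=0$ and $g_t'(a)>0$. The \emph{capacity} $\log(g_t'(a)/g_0'(a))$ is continuous and strictly increasing, and we use it as the time $t$. The map $g_t^{-1}$ extends continuously to the closed disc. For $t>0$ the tip $\gamma(t)$ has a single preimage $\xi_t$. The function $\xi$ extends continuously to $t=0$ and determines $\gamma$ through
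\begin{equation}\label{loewner}
\partial_tg_t=g_t\,\frac{\xi_t+g_t}{\xi_t-g_t}.
\end{equation}
Radial $\SLE_2$ started from harmonic measure corresponds to $\xi_t=\xi_0e^{\mathrm i\sqrt2B_t}$, where $\xi_0$ is uniform and $B$ is an independent standard Brownian motion.

\section{The Largest Maximizer of the Dual Problem}\label{sec:dual}

For a matching $\sigma$ and an admissible potential $p$,
\[
C(\sigma)-J(p)=\sum_i\big(p_{\sigma(i)}+c_{\sigma(i)}(X_i)-p^c(X_i)\big)+\sum_{j\ge1,\ j\notin A}(\beta_j+p_j).
\]
Every term is nonnegative, and $\min C=\max J$ by linear programming duality for bipartite matching. Hence $\sigma$ and $p$ are both optimal if and only if
\begin{equation}\label{slack}
X_i\in V_{\sigma(i)}(p)\ \text{ for all }i,\qquad p_j=-\beta_j\ \text{ for all roots }j\ge1.
\end{equation}
The same criterion holds after a red point has been inserted.

Almost everywhere $\nabla c_0(x)=x-\pi(x)$, where $\pi(x)$ is the point of $Z$ nearest to $x$. So for $j\ne k$ the gradient of $c_j-c_k$ is almost everywhere nonzero in $D$, and
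\begin{equation}\label{null}
\text{every level set of $c_j-c_k$ in $D$ has zero area.}
\end{equation}
Almost surely, then, two matchings of finite cost that assign some $X_i$ differently have different costs. Let $\sigma$ be the optimal matching, and let $x_j$ be the red partner of $j\in A$.

The next lemma is \cite[Lemma 4.1]{JKT} in our notation.

\begin{lemma}\label{lem:order}
Let $p,p'$ be potentials and let $U=\{j:p_j<p_j'\}$. If $j\in U$ and $k\notin U$, then $V_j(p')\cap V_k(p)=\varnothing$.
\end{lemma}
\begin{proof}
For $x\in V_j(p')$ we have $p_j+c_j(x)<p_j'+c_j(x)\le p_k'+c_k(x)\le p_k+c_k(x)$.
\end{proof}

A \emph{forest} is a map $f:A\to\{0,\dots,n\}$ whose iterates lead from every $j\in A$ to a root. Forests are the spanning trees of the complete graph on the indices, with the roots wired.

\begin{prop}\label{prop:tree}
The following statements hold almost surely.
\begin{enumerate}[label=\textup{(\roman*)}]
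\item The dual problem has a largest maximizer $p^+$.
\item A maximizer $p$ equals $p^+$ if and only if there is a forest $f$ with
\begin{equation}\label{tight}
x_j\in V_{f(j)}(p)\quad\text{for all }j\in A.
\end{equation}
This forest is unique.
\item If $a\in V_j(p^+)$ and $a$ lies in no cell of a root, then the excitation from $a$ is the path $a,\,y_j,\,x_j,\,y_{f(j)},\,x_{f(j)},\dots$, continued until a root is reached.
\end{enumerate}
\end{prop}
\begin{proof}
(i) By \eqref{slack}, the maximizers are the admissible $p$ that have the prescribed values at the roots and satisfy $p_{\sigma(i)}+c_{\sigma(i)}(X_i)\le p_k+c_k(X_i)$ for all $i,k$. This set is closed and stable under coordinatewise maxima. Taking $k=0$ shows that it is bounded above. So it has a largest element, as in \cite[Lemma 3.4]{JKT}.

(ii) Suppose that a maximizer $p\ne p^+$ satisfies \eqref{tight}. The set $U=\{j:p_j<p_j^+\}$ is nonempty and contains no root. Following $f$, we find $j\in U$ with $f(j)\notin U$. Then $x_j\in V_j(p^+)\cap V_{f(j)}(p)$, contrary to Lemma \ref{lem:order}.

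Conversely, draw an arrow from $j\in A$ to $k\ne j$ when $x_j\in V_k(p^+)$. Suppose that no root can be reached from some $j$. Let $U\subset A$ consist of $j$ and the indices that can be reached from it. No $x_l$ with $l\in U$ lies in a cell with index outside $U$. Raising $p^+$ on $U$ by a small constant thus preserves \eqref{slack}, which contradicts maximality. Hence we obtain a forest satisfying \eqref{tight} by choosing, for each $j$, the first arrow of a shortest route to a root.

By \eqref{slack} and \eqref{tight},
\begin{equation}\label{incr}
p_j-p_{f(j)}=(c_{f(j)}-c_j)(x_j),\qquad j\in A.
\end{equation}
Summing along the branch from $j$ expresses $p_j^+$ as $(c_{f(j)}-c_j)(x_j)$ plus a function of the other red points. If a second forest $f'$ satisfies \eqref{tight} and $f'(j)\neq f(j)$, then $(c_{f(j)}-c_{f'(j)})(x_j)$ equals a function of the other red points. By \eqref{null}, this has probability zero for each of the finitely many triples $(\sigma,f,f')$.

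(iii) Assign $a$ to $j$, then $x_j$ to $f(j)$, and so on up to a root, and leave the other red points as they were. The new matching satisfies \eqref{slack} with $p^+$, so both are optimal for the enlarged problem. By \eqref{null}, any optimal matching assigns $X_1,\dots,X_n$ in this way. By \eqref{slack} it assigns $a$ to an index in $A$, and $j$ is the only one available.
\end{proof}

\begin{theorem}\label{thm:law}
Given $\sigma$, the vector $(p_j^+)_{j\in A}$ has a density. Given $(\sigma,p^+)$, the forest of Proposition \ref{prop:tree} has law proportional to $\prod_{j\in A}w_{jf(j)}(p^+)$.
\end{theorem}
\begin{proof}
Fix a matching $\sigma$ of finite cost and a forest $f$. For arbitrary positions of the red points, put $t_j=(c_{f(j)}-c_j)(x_j)$ for $j\in A$. Define $p$ by \eqref{incr} and by its prescribed values at the roots. If $A$ is ordered by distance to the roots in $f$, the affine map $t\mapsto(p_j)_{j\in A}$ is triangular with unit diagonal. It therefore preserves Lebesgue measure.

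Let $E$ be the event that $\sigma$ is the optimal matching and $f$ is its forest. By \eqref{slack} and Proposition \ref{prop:tree}(ii), $E$ agrees up to a null set with the event
\[
p_j\ge-\beta_j\ \text{ and }\ x_j\in V_j(p)\cap V_{f(j)}(p)\ \text{ for }j\in A,\qquad X_i\in V_0(p)\ \text{ if }\sigma(i)=0,
\]
and $p=p^+$ on $E$. We apply the coarea formula to each $x_j$, using the function $c_{f(j)}-c_j$. Once the levels $t$ are fixed, so is $p$, and the conditions above constrain the red points separately. For every measurable $\psi\ge0$ we obtain
\[
\EE[\psi(p^+)\mathbf 1_E]=|D|^{-n}\int_{\{p_j\ge-\beta_j\}}\psi(p)\,|V_0(p)\cap D|^{n-|A|}\prod_{j\in A}w_{jf(j)}(p)\prod_{j\in A}dp_j .
\]
Only the product of conductances depends on $f$. Both claims follow.
\end{proof}

Theorem \ref{main1} follows from Proposition \ref{prop:tree}, Theorem \ref{thm:law} and Lemma \ref{lem:ust}(i). For the scaling limits, the only further information we need about $p^+$ is that its cells are small.

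\begin{lemma}\label{lem:small}
Let $\varphi_n=(p^+)^c$ and $h_n=2(2\osc_{\overline D}\varphi_n)^{1/2}$. Then $h_n\to0$ almost surely. We have $V_j\subset\overline B(y_j,h_n/2)$ for $j\ge1$, and also for $j=0$ in case \textup{(F)}. In case \textup{(W)}, the cells of the roots lie within distance $h_n$ of $\partial D$.
\end{lemma}
\begin{proof}
Write $\varphi^{\bar c}(y)=\sup_{x\in\overline D}\big(\varphi(x)-\frac12|x-y|^2\big)$. Since $p_j^+\ge\varphi_n^{\bar c}(y_j)$ and $J(p^+)=C(\sigma)\ge0$,
\[
\frac1n\sum_{i=1}^n\varphi_n(X_i)\ge\frac1n\sum_{j=1}^n\varphi_n^{\bar c}(y_j).
\]
This inequality is unchanged if a constant is added to $\varphi_n$. The functions $\varphi_n$ are uniformly Lipschitz, and almost surely both empirical measures converge to the uniform distribution. So any subsequential limit $\varphi$ of $\varphi_n-\min\varphi_n$ satisfies $\int_D\varphi\ge\int_D\varphi^{\bar c}$. As $\varphi^{\bar c}\ge\varphi$, the two functions are equal. This means that $\varphi(x)-\varphi(y)\le\frac12|x-y|^2$ in $D$, so $\varphi$ is constant. Hence $h_n\to0$.

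For $x\in V_j$ we have $c_j(x)=\varphi_n(x)-p_j^+\le\varphi_n(x)-\varphi_n(y_j)$, which gives the second claim. In case (W), $\varphi_n=0$ on $Z$. Thus $c_0(x)\le\osc\varphi_n$ on $V_0$, and $c_0(y_j)=-p_j^+\le-\varphi_n(y_j)\le\osc\varphi_n$ for every root $j\ge1$. This gives the last claim.
\end{proof}

\section{Random Walks on Power Diagrams}\label{sec:walk}

We isolate the properties shared by the power diagrams above and by their planar duals.

\begin{definition}
An \emph{$h$-network} in $D$ consists of a finite vertex set $I$, sites $y_i\in D$, and compact convex cells $V_i\subset\overline D\cap\overline B(y_i,h)$ with nonempty disjoint interiors. Two vertices are adjacent if the \emph{side} $F_{ij}=V_i\cap V_j$ has positive length $\ell_{ij}$. We require the following.
\begin{enumerate}[label=(n\arabic*)]
\item\label{n1} If $i,j$ are adjacent, then $y_j-y_i$ is an outer normal of $V_i$ along $F_{ij}$, and $w_{ij}=\ell_{ij}/|y_i-y_j|$.
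\item\label{n2} The network is free or wired. It is \emph{free} if $D$ is convex and the cells cover $\overline D$. It is \emph{wired} if $D$ is a Jordan domain and the cells lie in $D$ and cover $\{x\in D:\dist(x,\partial D)>h\}$. A wired network has an additional absorbing vertex $\dagger$, with conductances $w_{i\dagger}\ge0$ that vanish when $\dist(y_i,\partial D)>2h$. The side of the edge $i\dagger$ is $F_{i\dagger}=\partial V_i\setminus\bigcup_{j\ne i}V_j$, and its length is $\ell_{i\dagger}$.
\item\label{n3} Let $\lambda_e=\ell_e^2/w_e$, with $\lambda_e=0$ if $\ell_e=0$. For $z\in\overline D$ and $r\ge h$, the sum of $\lambda_e$ over the edges with an endpoint in $B(z,r)$ is at most $C_*r^2$.
\end{enumerate}
\end{definition}

We identify a vertex with its site when we speak of distances. Connected sets of vertices never contain $\dagger$. We draw paths through a fixed interior point of each cell and the midpoints of the sides, omitting a final step to $\dagger$. Two drawn paths then intersect only if they share a vertex. A drawn path is within $O(h)$ of the polygon through its sites.

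\begin{lemma}\label{lem:examples}
Almost surely the following are $h_n$-networks, with a universal constant $C_*$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item In case \textup{(W)}, the cells $V_j(p^+)$ with $j\in A$, with the roots merged into $\dagger$. This network is wired.
\item In case \textup{(F)}, the cells $V_j(p^+)$ with $0\le j\le n$. This network is free.
\item The planar dual of \textup{(b)}, with conductances $1/w_e$ and with the outer face as $\dagger$. This network is wired.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $p=p^+$, $\varphi=p^c$ and $h=h_n$. We have $V_j=\overline D\cap\{G_j\ge p_j\}$, where $G_j=\min_{k\ne j}(p_k+c_k)-c_j$ is concave on $\RR^2$ and does not depend on $p_j$. By Theorem \ref{thm:law}, almost surely $p_j\ne\max_{\overline D}G_j$ and $p_j>-\beta_j$ for all $j\in A$. Since $x_j\in V_j$, the first fact shows that $V_j$ has interior points. In case (W) the second shows that the convex set $\{G_j\ge p_j\}$ misses $Z$, so it equals $V_j$. In case (F) the argument also applies to $V_0$, which is nonempty by \eqref{tight}, after subtracting $p_1$ from all coordinates. For (a) and (b), conditions \ref{n1} and \ref{n2} now follow from \eqref{cond} and Lemma \ref{lem:small}.

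The function $\Phi(x)=\frac12|x|^2-\varphi(x)$ is convex on $\RR^2$. Its subdifferential at $x$ is the convex hull of the blue points and points of $Z$ that attain the minimum defining $\varphi(x)$. For $z\in\overline D$, any such point is within $|x-z|+2h$ of $x$. In case (W) this follows from Lemma \ref{lem:small}. In case (F), if $z\in V_k$ and $j$ attains the minimum, then $p_j\geq\varphi(y_j)$ and $p_k\le\varphi(z)$ give $c_j(x)\le c_k(x)+\osc\varphi$. The divergence theorem now yields $\Delta\Phi(B(z,2r))\le Cr^2$ for $r\ge h$. The mass that $\Delta\Phi$ gives to a side is the integral of the jump of $\nabla\Phi$, namely $\int_{F_e}\diam\partial\Phi\,d\cH^1$. By \eqref{cond}, $w_e\ge\int_{F_e}(\diam\partial\Phi)^{-1}d\cH^1$. The Cauchy--Schwarz inequality gives $\lambda_e\le\Delta\Phi(F_e)$, and \ref{n3} follows.

For (c), the sites are the points $v\in D$ at which at least three cells meet. The cell of $v$ is the polygon $\partial\Phi(v)=\operatorname{conv}\{y_j:v\in V_j\}$, which lies in $D\cap\overline B(v,h/2)$. Each side $F_{ij}$ issuing from $v$ is an outer normal to a side $[y_i,y_j]$ of this polygon. It ends either at the site of the neighboring polygon or on $\partial D$, and it has length at most $h$. Since $1/w_{ij}=|y_i-y_j|/\ell_{ij}$, we get \ref{n1}. The quantity $\lambda_{ij}=\ell_{ij}|y_i-y_j|$ is the same for an edge and its dual. Merging parallel edges to $\dagger$ does not increase the sum of the $\lambda_e$, by Cauchy--Schwarz. So \ref{n3} holds.

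Finally, let $y\in D$ with $\dist(y,\partial D)>h$. A maximizer $x\in\overline D$ of $\varphi(x)-\frac12|x-y|^2$ is within $h/2$ of $y$. It is therefore interior, and $y\in\partial\Phi(x)$. For almost every $y$ this forces $x$ to be a dual site. Since the polygons are closed, \ref{n2} follows.
\end{proof}

In the rest of this section we fix an $h$-network. Constants depend only on $D$ and $C_*$ unless stated otherwise. Functions vanish at $\dagger$, and we write
\[
\cE(u,v)=\sum_{\{i,j\}}w_{ij}(u_i-u_j)(v_i-v_j).
\]
If $0\le u\le1$ and $u$ is subharmonic on the support of $\chi$, then $\cE(u,\chi^2u)\le0$. Hence
\begin{equation}\label{cacc}
\cE(\chi u,\chi u)=\cE(u,\chi^2u)+\sum_{\{i,j\}}w_{ij}u_iu_j(\chi_i-\chi_j)^2\le\sum_{\{i,j\}\subset I}w_{ij}(\chi_i-\chi_j)^2 .
\end{equation}
If $\chi_i=\chi(y_i)$ with $\chi$ Lipschitz, each term on the right is at most $\lambda_{ij}\operatorname{Lip}(\chi)^2$.

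In the wired case let $\Psi$ be the identity of $\RR^2$. In the free case let $\Psi$ be a bi-Lipschitz map of $\overline D$ onto a closed disc. A \emph{circle} about $z$ is a level set of $\varrho=|\Psi-\Psi(z)|$. Circles are connected. We say that a circle meets $i$ if it meets $V_i$. In the wired case it meets $\dagger$ if it meets the closure of the complement of the cells.

\begin{lemma}\label{lem:circle}
Let $z\in\overline D$, $\e\ge h$ and $r\ge C\e$. Suppose that $u:I\to[0,1]$ is subharmonic wherever $\e<|y_i-z|<r$. Then there is $\rho$, with $\varrho<\rho$ on $B(z,4\e)$ and $\varrho>\rho$ off $B(z,r/4)$, such that the oscillation of $u$ over the vertices met by $\{\varrho=\rho\}$ is at most
\[
\omega(r/\e):=C\big(\log(r/\e)\big)^{-1/2}.
\]
\end{lemma}
\begin{proof}
Let $\chi$ be the piecewise linear function of $|x-z|$ that equals $1$ on $[2\e,r/2]$ and vanishes outside $(\e,r)$. By \ref{n3} at the scales $2\e$ and $r$, the right side of \eqref{cacc} is at most $C$. There are at least $C^{-1}\log(r/\e)$ disjoint shells $\{s<\varrho<2s\}$ between $B(z,4\e)$ and the complement of $B(z,r/4)$. Each side meets a bounded number of them. So for one shell, the edges whose sides meet it carry energy at most $C/\log(r/\e)$.

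For $e=\{i,j\}$ write $|du(e)|=|u_i-u_j|$. Let $m(\rho)$ be the sum of $|du(e)|$ over the sides that meet $\{\varrho=\rho\}$. The set $\varrho(F_e)$ has measure at most $C\ell_e$. Summing over the sides that meet the chosen shell, we get
\[
\int_s^{2s}m(\rho)\,d\rho\le C\sum\ell_e|du(e)|\le C\Big(\sum\lambda_e\Big)^{1/2}\Big(\sum w_e|du(e)|^2\Big)^{1/2}\le\frac{Cs}{\sqrt{\log(r/\e)}} .
\]
All but finitely many circles avoid the endpoints of the sets $V_i\cap V_j$. For such a circle, the vertices it meets are joined by the edges whose sides it meets. The oscillation is then at most $m(\rho)$, and the claim follows.
\end{proof}

We enlarge the constant in $\omega$ so that $\omega(r/\e)\ge1$ when $\e<r<C\e$.

\begin{lemma}\label{lem:beurling}
Let $z\in\overline D$ and $h\le\e<r$. Let $K$ be a connected set with one vertex in $\overline B(z,\e)$ and one outside $B(z,r)$. The walk started in $\overline B(z,\e)$ leaves $B(z,r)$ before hitting $K\cup\{\dagger\}$ with probability at most $\omega(r/\e)$. The same bound holds for crossing in the opposite direction. In the wired case the bounds also hold with $K=\varnothing$ if $\dist(z,\partial D)\le\e$ and $r\le\frac12\diam D$.
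\end{lemma}
\begin{proof}
Let $u$ be the probability in question, as a function of the starting vertex, with $u=0$ on $K$. It is subharmonic in the annulus. The circle from Lemma \ref{lem:circle} meets $K$, or in the last case meets $\partial D$ and hence $\dagger$. So $u\le\omega(r/\e)$ at every vertex met by the circle. A crossing walk must visit one of these vertices.
\end{proof}

Fix $\theta\in(0,1)$ with $\omega(1/\theta)\le\frac12$. We shall use the maximum principle in the following form. Suppose that $u$ is a positive multiple of the probability of hitting a set $H$ before some other set. If $u_i>0$, then the component of $\{u\ge u_i\}$ containing $i$ meets $H$.

\begin{lemma}\label{lem:harnack}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $h\le\theta r$. Let $u\ge0$ be superharmonic at the vertices in $B(y_i,r)$, none of which is adjacent to $\dagger$. If the component of $\{u\ge u_i\}$ containing $i$ leaves $B(y_i,r)$, then $u_j\ge u_i/2$ whenever $|y_j-y_i|\le\theta r$.
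\item For $0<\delta<\diam D$ there are $q(\delta),h_0(\delta)>0$ such that the following holds if $h\le h_0(\delta)$. Let $\alpha$ be a curve in $\overline D$ from $x$ to $x'$, with $\dist(\alpha,\partial D)\ge3\delta$ in the wired case. With probability at least $q(\delta)$, the walk from a cell containing $x$ reaches $B(x',\delta)$ before leaving the $2\delta$-neighborhood of $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Lemma \ref{lem:beurling}, with probability at least $\frac12$ the walk from $j$ hits the component no later than it leaves the ball. Apply optional stopping.

(ii) Let $H$ be the set of vertices whose cells meet $B(x',\delta/2)\cap D$. For small $h$ it is connected, lies in $B(x',\delta)$, and has diameter greater than $\delta/3$. Let $u$ be the probability of hitting $H$ before leaving the neighborhood. By the maximum principle, (i) applies with $r=\delta/8$ at every vertex whose cell meets $\alpha$ and at which $u>0$. Since $D$ is bounded, $x'$ and $x$ are joined by a chain of at most $C(\delta)$ points of $\alpha$ with steps at most $\theta\delta/16$. Apply (i) along this chain.
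\end{proof}

The orthogonality in \ref{n1} identifies the limiting operator as the Laplacian.

\begin{lemma}\label{lem:harmonic}
Consider $h_n$-networks with $h_n\to0$ and a common $C_*$, and an open set $O\subset D$. Suppose that on each compact subset of $O$ the functions $u_n$ are uniformly bounded, and harmonic for large $n$. Then a subsequence converges locally uniformly to a harmonic function on $O$.
\end{lemma}
\begin{proof}
Let $\bar u_n$ be the function equal to $(u_n)_i$ on $V_i$. Suppose that $\overline B(z,2r)\subset O$. Lemma \ref{lem:circle} and the maximum principle bound the oscillation of $u_n$ on $B(z,\e)$ by a multiple of $\omega(r/\e)$ once $h_n\le\e$. So a subsequence of $\bar u_n$ converges locally uniformly to a continuous function.

Let $\psi\in C_c^\infty(O)$, write $u=u_n$, and put $\nu_{ij}=(y_j-y_i)/|y_j-y_i|$. Integrating by parts in each cell and using \ref{n1},
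\[
-\int\bar u\,\Delta\psi=\sum_{\{i,j\}}(u_j-u_i)\int_{F_{ij}}\nu_{ij}\cdot\nabla\psi\,d\cH^1=\cE(u,\psi)+O\Big(h_n\|D^2\psi\|_\infty\sum\ell_e|du(e)|\Big).
\]
The last sum is over the edges near the support of $\psi$. It is bounded by \eqref{cacc}, \ref{n3} and Cauchy--Schwarz. Since $\cE(u,\psi)=0$, the limit is harmonic by Weyl's lemma.
\end{proof}

\section{Convergence to $\SLE_2$}\label{sec:sle}

Throughout this section we consider deterministic $h_n$-networks in $D$, with $h_n\to0$ and a common $C_*$. Let $K_n$ be the union of a fixed number of connected sets of vertices, at least one in the free case. We assume that each of them converges in the Hausdorff distance to a continuum with more than one point. Let $\Sigma$ be the union of these continua, together with $\partial D$ in the wired case. The walk is absorbed at $K_n\cup\{\dagger\}$. By Lemma \ref{lem:beurling}, for every $s>0$,
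\begin{equation}\label{absorb}
\lim_{\delta\to0}\,\limsup_{n\to\infty}\,\max_{\dist(y_i,\Sigma)\le\delta}\PP_i(\text{the walk moves a distance $s$ before absorption})=0.
\end{equation}
Let $a_n$ be vertices converging to $a\in D\setminus\Sigma$, and let $\gamma_n$ be the loop erasure of the absorbed walk from $a_n$.

An \emph{$(r,\e)$-quasi-loop} of a path is a pair of its vertices at distance at most $\e$ such that the subpath between them has diameter at least $r$. The next proof follows \cite[Section 3]{Sch}.

\begin{lemma}\label{lem:quasi}
For every $r>0$,
\begin{equation}\label{noquasi}
\lim_{\e\to0}\,\limsup_{n\to\infty}\,\PP\big(\gamma_n\text{ has an $(r,\e)$-quasi-loop}\big)=0.
\end{equation}
The laws of $\gamma_n$ are tight. Every subsequential limit is almost surely a simple curve from $a$ to $\Sigma$ that meets $\Sigma$ only at its end.
\end{lemma}
\begin{proof}
Let $s=r/10$, and cover $\overline D$ by finitely many balls $B(z,s)$. If $\e\le s$, then for one of these $z$ both vertices of a quasi-loop lie in $B=B(z,2s)$, while the subpath between them leaves $B'=B(z,4s)$. Fix $z$. Let $\tau_1$ be the first time the walk is in $B$. Let $\tau_{k+1}$ be its first time in $B$ after the first exit from $B'$ that follows $\tau_k$. Let $N$ be the number of these times that occur.

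We first show that $N$ is tight. By \eqref{absorb}, choose $\delta_0<s/10$ so that a walk within $10\delta_0$ of $\Sigma$ is absorbed before moving $s/2$ with probability at least $\frac12$, for large $n$. From any other vertex, apply Lemma \ref{lem:harnack}(ii) to the segment of length $3\delta_0$ pointing to the nearest point of $\Sigma$. With probability at least $q(\delta_0)$, the walk gets closer to $\Sigma$ by $\delta_0$ along a trajectory of diameter less than $s$. Thus, from any vertex and with probability bounded below, the walk is absorbed after a bounded number of stages of diameter at most $s$. No stage contains a whole passage from $B$ to the outside of $B'$. By the Markov property, $N$ has an exponential tail, uniformly for large $n$.

Now fix $\delta\in(0,s)$. Let $E_\delta$ be the event that the walk moves a distance $s$ after first coming within $\delta$ of $\Sigma$. Suppose that $E_\delta$ fails and that $\gamma_n$ visits $i,l,j$ in this order, where $(i,j)$ is a quasi-loop in $B$ and $l\notin B'$. Then $\dist(y_i,\Sigma)>\delta$. Let $t_l<t_j$ be the times at which $l$ and $j$ are added to the loop erasure for the last time. There is $k\le N$ with $t_l<\tau_k\le t_j$. After time $t_l$ the walk never visits a vertex that precedes $l$ on $\gamma_n$.

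Consider the loop erasure at time $\tau_k$. Call a \emph{strand} a maximal subpath of it in $B'$ that meets $B$ and is followed by a vertex outside $B'$. There are at most $k$ strands, and $i$ lies on one of them. So after $\tau_k$ the walk comes within $\e$ of a vertex of some strand that lies in $B$ and is farther than $\delta$ from $\Sigma$, and yet it never hits that strand. For given $k$ and a given strand, stop the walk at the first such approach. For large $n$ there is no absorption within $\delta/2$ of the vertex approached. Lemma \ref{lem:beurling} bounds the probability of missing the strand by $\omega(\delta/2\e)$. For every $m$ and large $n$, the probability of a quasi-loop associated with $z$ is thus at most
\[
\PP(E_\delta)+\PP(N>m)+m^2\omega(\delta/2\e).
\]
Let $n\to\infty$, then $\e\to0$, and finally $m\to\infty$ and $\delta\to0$. This proves \eqref{noquasi}.

Cut $\gamma_n$ each time the current piece reaches diameter $r$. If there is no $(r,\e)$-quasi-loop, the cutting points are $\e$-separated, so their number is at most $C\e^{-2}$. Tightness follows from Lemma \ref{lem:AB}. If a limit curve is not simple, then for some $r$ and every $\e$ the approximating paths eventually have $(r,\e)$-quasi-loops. By \eqref{noquasi} this has probability zero. The last assertion follows from \eqref{absorb}.
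\end{proof}

For the rest of the section the networks are wired. We assume that $D'=D\setminus\Sigma$ is simply connected and has locally connected boundary, and we wire $K_n$ to $\dagger$. For a simple path $\pi$ from the root with last vertex $v$, put
\[
M_\pi(i)=\frac{\PP_i(\text{the walk first hits $\pi\cup K_n\cup\{\dagger\}$ at $v$})}{\PP_{a_n}(\text{the walk first hits $\pi\cup K_n\cup\{\dagger\}$ at $v$})}
\]
whenever the denominator is positive. This is the observable of \cite{LSW}.

\begin{lemma}\label{lem:martin}
Let $\gamma$ be a simple curve as in \eqref{loewner}, and let $t>0$. Suppose that paths $\pi_n$ as above converge to $\gamma[0,t]$. Then, locally uniformly in $D_t$,
\[
M_{\pi_n}\to M_t:=\re\frac{\xi_t+g_t}{\xi_t-g_t}.
\]
\end{lemma}
\begin{proof}
Write $u_n=M_{\pi_n}$ and $\zeta=\gamma(t)$, and let $v_n$ be the last vertex of $\pi_n$. We claim that $u_n$ is bounded outside $B(\zeta,\e)$, uniformly for large $n$, for each $\e>0$.

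By the Schoenflies theorem there is a homeomorphic coordinate $w\in\mathbb C$ on the plane with the following properties. The point $\zeta$ is $w=0$, the set $\{|w|\le2\}$ lies in $D'\cap B(\zeta,\e)$, and $\gamma[0,t]$ meets this set in the segment $[-2,0]$. Let $o_n$ be a vertex whose cell contains the point $w=1$. Consider the arcs $\alpha^\pm=\{e^{\pm\mathrm is}:0\le s\le5\pi/4\}$. Call a trajectory from $o_n$ \emph{of type $\pm$} if, in the coordinate $w$, it stays within $1/10$ of $\alpha^\pm$ and ends within $1/10$ of its far end. By Lemma \ref{lem:harnack}(ii), the walk begins with a trajectory of either given type with probability at least some $q>0$, for large $n$.

A trajectory of either type crosses $\pi_n$, and we stop it at its first vertex on $\pi_n$. This vertex is near $w=-1$. Take one stopped trajectory of each type, and join their ends along $\pi_n$. The joining piece stays near $w=-1$, because $\pi_n$ converges uniformly to a simple curve. We obtain a closed path in $\{\frac12<|w|<\frac32\}$ that winds once around $0$. It separates $v_n$ from the outside of $B(\zeta,\e)$.

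Let $i$ be a vertex outside $B(\zeta,\e)$ with $u_n(i)>0$. By the maximum principle, $u_n\ge u_n(i)$ along some path from $i$ to $v_n$. This path avoids $\pi_n\setminus\{v_n\}$, so it meets one of the two stopped trajectories. That is true for every pair of trajectories, so it meets every stopped trajectory of one of the two types. Optional stopping gives $u_n(o_n)\ge q\,u_n(i)$. Next, apply Lemma \ref{lem:harnack}(i) along a fixed curve in $D_t$ from the point $w=1$ to $a$. This gives $u_n(o_n)\le C'u_n(a_n)=C'$, with $C'$ independent of $n$. The claim follows.

By Lemma \ref{lem:harmonic}, any subsequence has a further subsequence that converges to a harmonic function $u\ge0$ on $D_t$ with $u(a)=1$. By the claim and Lemma \ref{lem:beurling}, $u$ tends to zero at every point of $\partial D_t\setminus\{\zeta\}$. So $u\circ g_t^{-1}$ is a positive harmonic function on the disc that vanishes on the circle except at $\xi_t$. It is therefore the Poisson kernel with pole $\xi_t$.
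\end{proof}

\begin{prop}\label{prop:sle}
The time reversal of $\gamma_n$ converges in law to radial $\SLE_2$ in $D'$, aimed at $a$ and started from harmonic measure.
\end{prop}
\begin{proof}
By Lemma \ref{lem:quasi} and Skorokhod's theorem, we may assume along a subsequence that the reversed paths converge almost surely to a simple curve $\gamma$ as in \eqref{loewner}. We must identify the law of $\xi$.

Let $\pi_n^k$ consist of the first $k$ steps of the reversed path. Join its start to $\partial D'$ by a shortest segment, and define its capacity through the component of its complement in $D'$ that contains $a$. For $t>0$ let $k_n(t)$ be the first $k$ at which this capacity is at least $t$. This is a stopping time. Carath\'eodory's kernel theorem and the strict monotonicity of the capacity of $\gamma$ give $\pi_n^{k_n(t)}\to\gamma[0,t]$. Fix $T$. By Koebe's theorem there is a deterministic $r>0$ such that $B(a,2r)\subset D'$ and $\pi_n^{k_n(T)}$ avoids $B(a,2r)$ for large $n$.

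Let $|z-a|<\theta r/2$, and let $z_n\to z$ be vertices. Apply Lemma \ref{lem:ust}(i), sampling first the branch from the last vertex of $\pi$. It gives
\[
M_\pi(z_n)=\frac{\PP(\text{the reversed branch from $z_n$ begins with }\pi)}{\PP(\text{the reversed branch from $a_n$ begins with }\pi)} .
\]
While $\pi$ avoids $B(a,2r)$, neither branch has ended. Moreover the numerator and denominator vanish together, since $z_n$ and $a_n$ are connected inside this ball. So the likelihood ratio $M_{\pi_n^k}(z_n)$, stopped at $k_n(T)$, is a martingale of mean one. It is at most $2$ by Lemma \ref{lem:harnack}(i). We test the martingale identity against bounded continuous functions of $\pi_n^{k_n(s)}$ and use Lemma \ref{lem:martin}. It follows that $(M_t(z))_{0<t\le T}$ is a bounded martingale of mean one in the filtration of $\gamma$.

Letting $t\to0$, we see that the Poisson integral of the law of $\xi_0$ equals one near the origin. Hence $\xi_0$ is uniform. Next put $N_t=e^t\bar\xi_t$ and $w=g_0(z)$. By \eqref{loewner},
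\[
g_t=e^tw+2e^t\Big(\int_0^tN_s\,ds\Big)w^2+O(w^3),
\]
and therefore
\[
\frac{\xi_t+g_t}{\xi_t-g_t}=1+2N_tw+2\Big(N_t^2+2N_t\int_0^tN_s\,ds\Big)w^2+O(w^3).
\]
Taking Fourier coefficients of $M_t$ on a small circle, we find that both displayed coefficients are continuous martingales. It\^o's formula then gives $d\langle N,N\rangle_t=-2N_t^2\,dt$, and so $d\log N_t=dN_t/N_t+dt$. Write $\xi_t=e^{\mathrm i\vartheta_t}$. Then $d\vartheta_t=\mathrm i\,dN_t/N_t$, so $\vartheta$ is a continuous local martingale with $d\langle\vartheta\rangle_t=2\,dt$. By L\'evy's theorem, $(\vartheta_t-\vartheta_0)/\sqrt2$ is a Brownian motion independent of $\xi_0$.
\end{proof}

\begin{theorem}\label{thm:wired}
Consider wired $h_n$-networks in $D$ with $h_n\to0$ and a common $C_*$. The branches of their weighted spanning trees, from vertices converging to distinct points $z_1,\dots,z_k\in D$, converge jointly in law to $(\gamma^{z_1},\dots,\gamma^{z_k})$. Almost surely $\gamma^z$ avoids any given point $z'\in D\setminus\{z\}$.
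\end{theorem}
\begin{proof}
Consider the probability that the walk visits $B(z',\e)$ before $\dagger$. By Lemmas \ref{lem:beurling} and \ref{lem:harmonic}, its subsequential limits are harmonic off $\overline B(z',\e)$, are at most $1$, and vanish on $\partial D$. Their value at $z$ is thus $O(1/\log(1/\e))$. So almost surely no limit of branches from $z$ passes through $z'$.

We now argue by induction on $k$. Assume that the first $k-1$ branches converge almost surely, and let $K_n$ be their union. The complement of the limit curves in $D$ contains $z_k$. It arises by successively removing simple slits, so it is simply connected and has locally connected boundary. By Lemma \ref{lem:ust}(i) and Proposition \ref{prop:sle}, the conditional law of the new part of the $k$th branch converges to that of a reversed radial $\SLE_2$ in this domain. Its continuation along the earlier branches converges too, because their limits are simple.
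\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Condition on $(\sigma,p^+)$. By Theorem \ref{thm:law}, the forest is the weighted spanning tree of the network in Lemma \ref{lem:examples}(a). By Proposition \ref{prop:tree}(iii) and Lemma \ref{lem:small}, for large $n$ each excitation is within $O(h_n)$ of the corresponding branch, and $h_n\to0$ almost surely. Theorem \ref{thm:wired} shows that the conditional laws converge almost surely. Taking expectations completes the proof.
\end{proof}

\section{Excitations of Perfect Matchings}\label{sec:free}

Assume (F). As in the last proof, we condition on $(\sigma,p^+)$. We may thus work with a deterministic sequence of networks as in Lemma \ref{lem:examples}(b), with $h_n\to0$. Let $a_n$ be the vertex whose cell contains $a$, and let $b_n$ be the vertex with site $b$. The excitation is within $O(h_n)$ of the path $\eta_n$ from $a_n$ to $b_n$ in the weighted spanning tree. We prove tightness on this network and identify the limit on its dual.

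\begin{lemma}\label{lem:freetight}
The laws of $\eta_n$ are tight, and every subsequential limit is almost surely a simple curve from $a$ to $b$ in $\overline D$.
\end{lemma}
\begin{proof}
As in Lemma \ref{lem:quasi}, it suffices to prove \eqref{noquasi} for $\eta_n$. Fix $x_0\in D\setminus\{a,b\}$ and a small $\delta>0$. Let $K_n$ be the set of vertices whose cells meet $B(x_0,\delta)$. In the tree with $K_n$ wired, sample the branch $\gamma_n$ from $a_n$. Then run the walk from $b_n$ until it hits $\gamma_n\cup K_n$, and let $\gamma_n'$ be its loop erasure.

The path $\gamma_n$ crosses an annulus about $x_0$ with inner radius $2\delta$ and a fixed outer radius $r_0<\min(|a-x_0|,|b-x_0|)$. By Lemma \ref{lem:beurling}, $\gamma_n'$ ends at a vertex $v\in\gamma_n\setminus K_n$, except with probability at most $\omega(r_0/2\delta)$. On this event, in the coupling of Lemma \ref{lem:ust}(ii), $\eta_n$ follows $\gamma_n$ up to $v$ and then follows $\gamma_n'$ backwards.

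Lemma \ref{lem:quasi} applies to the branches from $a_n$ and from $b_n$ to $K_n$. It controls the quasi-loops with both vertices on $\gamma_n$ or both on $\gamma_n'$. Now suppose that $(i,j)$ is an $(r,\e)$-quasi-loop of $\eta_n$ with $i\in\gamma_n$ and $j\in\gamma_n'$. By Lemma \ref{lem:beurling}, except with probability $\omega(\e^{-1/2})$, the second walk stays in a ball of radius $2\sqrt\e$ after first coming within $\e$ of $\gamma_n$. In that case the part of $\gamma_n'$ from $j$ to $v$ has diameter at most $4\sqrt\e$. For small $\e$, the pair $(i,v)$ is then an $(r/2,5\sqrt\e)$-quasi-loop of $\gamma_n$, and Lemma \ref{lem:quasi} applies again. So the left side of \eqref{noquasi} for $\eta_n$ is at most $\omega(r_0/2\delta)$. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Lemma \ref{lem:ust}(iii), the sides that the spanning tree does not cross form the weighted spanning tree of the wired network in Lemma \ref{lem:examples}(c). Choose dual vertices $z_{k,n}\to z_k$. Let $\gamma_{k,n}$ be the branch from $z_{k,n}$, drawn along the sides of the power diagram up to $\partial D$. It is disjoint from $\eta_n$. By Lemma \ref{lem:freetight} and Theorem \ref{thm:wired}, we may assume along a subsequence that almost surely $\eta_n\to\eta$ and $\gamma_{k,n}\to\gamma^{z_k}$ for all $k$, with $\eta$ simple.

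We claim that $\eta$ respects every $\gamma^{z_k}$. Suppose that $z_k\notin\eta$. Since $a,b\notin\gamma^{z_k}$, there is a path $\alpha$ from $b$ to $a$ in $D\setminus\gamma^{z_k}$. Close $\eta_n$ up by $\alpha$ and two short segments. For large $n$ the resulting loop lies in $D\setminus\gamma_{k,n}$, which is simply connected and omits $z_{k,n}$. Its winding number about $z_{k,n}$ is therefore zero. In the limit, $\eta$ followed by $\alpha$ has winding number zero about $z_k$. This loop is thus contractible in $\overline D\setminus\{z_k\}$, which proves the claim.

Next, let $\eta$ and $\eta'$ be simple curves from $a$ to $b$ that respect every $\gamma^{z_k}$. The loop formed by $\eta$ and the reversal of $\eta'$ has winding number zero about each $z_k$ not on it. By density, it has winding number zero about every point not on it. Suppose that some $x\in\eta$ is not on $\eta'$. After straightening $\eta$ by the Schoenflies theorem, we see that the winding numbers on the two sides of $\eta$ near $x$ differ by one. This is a contradiction. Hence $\eta\subset\eta'$, and by symmetry $\eta=\eta'$.

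Any two subsequential limits can be coupled so that they share the curves $(\gamma^{z_k})$, and they then coincide. This proves the convergence of $\eta_n$ and property (1).

A conformal map between bounded convex domains extends to a homeomorphism of their closures. It preserves the law of the wired branches, as well as the relation of respecting a branch. So (2) follows from (1).

For (3), wire the vertices of the primal network whose cells touch $\partial D$. They form a connected set, and the result is a wired $h_n$-network. Here \ref{n3} follows from Cauchy--Schwarz, as in Lemma \ref{lem:examples}(c). By Lemma \ref{lem:ust}(ii), we may take its spanning tree to be contained in the original one. By Theorem \ref{thm:wired}, its branches from $a_n$ and $b_n$ converge to $(\gamma^a,\gamma^b)$. We pass to a joint subsequential limit with $\eta_n$. If the second limit curve lands on the first inside $D$, then for large $n$ the discrete branches merge before the root, and $\eta_n$ is the path from $a_n$ to $b_n$ in their union. Letting $n\to\infty$ gives (3).
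\end{proof}

\end{document}
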